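\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Hess}{Hess}


\begin{document}

\title{Covariance Controls Concentration for Multivariate Log-Concave and Ultra Log-Concave Distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove a Kannan--Lov\'asz--Simonovits inequality on the integer lattice. For every distribution on $\Z^d$ that is log-concave in the Lorentzian sense, and in particular for every multivariate ultra log-concave distribution, the Poincar\'e constant is at most $C(\sigma^2+\log(3d))$, where $\sigma^2$ is the largest eigenvalue of the covariance matrix. Linear functions therefore determine this constant up to an absolute factor as soon as $\sigma^2\geq\log(3d)$. We give applications to intrinsic volumes of Minkowski sums, to matroids, and to random walks on the lattice points of generalized permutohedra.
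\end{abstract}

\section{Introduction}

Let $e_1,\dots,e_d$ be the standard basis of $\Z^d$, let $e_0=0$, and write $\Sigma x=x_1+\dots+x_d$. We call a finitely supported function $p\colon\Z^d\to[0,\infty)$ \emph{log-concave} if its support is $M^\natural$-convex and, for every $x\in\Z^d$,
\begin{equation}\label{def}
\big(p(x+e_i+e_j)\big)_{0\leq i,j\leq d}\quad\text{has at most one positive eigenvalue.}
\end{equation}
The condition on the support means that the points $(-\Sigma x,x)$ with $p(x)>0$ satisfy the exchange axiom for the bases of a discrete polymatroid. If $p$ is supported on $\N^d$ and $N$ is at least the largest value of $\Sigma x$ on the support, then by \cite[Theorem 2.25]{BH}, $p$ is log-concave exactly when the polynomial
\begin{equation}\label{poly}
\sum_x p(x)\,\frac{y_0^{N-\Sigma x}}{(N-\Sigma x)!}\,\frac{y^x}{x!}
\end{equation}
is Lorentzian. A function with infinite support is called log-concave if its restrictions to all large cubes $[-R,R]^d$ are.

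A random vector is \emph{log-concave} if its mass function $p$ is. A random vector in $\N^d$ is \emph{ultra log-concave} if $x!\,p(x)$ is log-concave. The second property implies the first: up to congruence, division by $x!$ only lowers diagonal entries in \eqref{def}. For $d=1$ these are the classical notions. In higher dimension they originate in the theory of log-concave polynomials \cite{Gu,AOV,BH}. Examples come from mixed volumes, matroids, lattice points of generalized permutohedra \cite{BH}, and weights of semistandard tableaux \cite{HMMS}.

Aravinda, Marsiglietti and Melbourne \cite{AMM} showed that an ultra log-concave variable concentrates at least as well as the Poisson variable with the same mean. Chen and Wang \cite{CW} extended this to $\N^d$, for downward closed supports. With
$$ \nabla_if(x)=f(x)-f(x-e_i),\qquad|\nabla f|^2=\sum_i(\nabla_if)^2, $$
they also proved the Poincar\'e inequality
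\begin{equation}\label{CW}
\Var f(X)\leq\sum_i\E\big[X_i\,(\nabla_if(X))^2\big].
\end{equation}
See \cite{ALOV,CGM} for the homogeneous case. These bounds measure fluctuations by the size of $X$, which can be far larger than its variance. On $\R^d$, the concentration of a log-concave vector is governed by its covariance alone. This is the conjecture of Kannan, Lov\'asz and Simonovits \cite{KLS}, proved in 2026 \cite{SZ,BKL,BK}.

In this article, we prove the lattice counterpart, up to an additive logarithm. Throughout, $C,c>0$ are absolute constants that may change from line to line, and $\|\cdot\|$ is the operator norm.

\begin{theo}\label{main}
Let $X$ be a log-concave random vector in $\Z^d$, and let $\sigma^2=\|\Cov X\|$. Then, for every $f\colon\Z^d\to\R$,
$$ \Var f(X)\leq C\big(\sigma^2+\log(3d)\big)\,\E|\nabla f(X)|^2. $$
More generally, if $\Cov X\preceq\diag(w_1,\dots,w_d)$, then
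$$ \Var f(X)\leq C\sum_{i=1}^d\big(w_i+\log(3d)\big)\,\E\big[(\nabla_if(X))^2\big]. $$
\end{theo}

Linear functions show that no constant smaller than $\sigma^2$ can work in the first inequality. The theorem is thus of optimal order for \emph{every} log-concave $X$ with $\sigma^2\geq\log(3d)$. We do not know whether $\log(3d)$ can be replaced by $1$.

\begin{coro}\label{conc}
In the setting of Theorem \ref{main}, suppose that $|\nabla f|\leq1$ on the support of $X$. Then, for all $t\geq0$,
$$ \P\big(|f(X)-\E f(X)|\geq t\big)\leq2\exp\Big(-\frac{ct}{\sqrt{\sigma^2+\log(3d)}}\Big). $$
\end{coro}

For $d=1$, the Poincar\'e constant was bounded by the variance in \cite{GK}. We know of no earlier result of this kind in high dimension. For the ultra log-concave vectors of \cite{CW} one has $\Cov X\preceq\diag(\E X_1,\dots,\E X_d)$, so the Poisson scale is the worst case of Theorem \ref{main}, apart from the logarithm. Our proof uses $M^\natural$-convexity only to reduce to downward closed supports, so it covers that class directly.

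Theorem \ref{main} contains the continuous statement. Indeed, if $V$ is smooth with positive definite Hessian on a cube, then the restriction of $e^{-V}$ to a fine grid satisfies \eqref{def}, and the term $\log(3d)$ disappears as the mesh tends to $0$. Our proof uses the continuous theorem, but it cannot simply be applied after smoothing. Already for a geometric variable, no Gaussian convolution is log-concave, because its density has a periodic factor in the tail. Nor can \eqref{def} be replaced by the existence of a log-concave extension to $\R^d$: the uniform distribution on $\{(0,0),(1,1)\}$ has one, and satisfies no Poincar\'e inequality.

The theorem also gives a thin-shell estimate and its version for all quadratic forms.

\begin{prop}\label{quad}
In the setting of Theorem \ref{main}, for every symmetric matrix $M$,
$$ \Var\big\langle X-\E X,\,M(X-\E X)\big\rangle\leq C\big(\sigma^2+\log(3d)\big)^2\,\|M\|_{\HS}^2. $$
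\end{prop}

The proof rests on three observations.
\begin{enumerate}
\item After multiplication by a Gaussian factor $e^{-t|x|^2/2}$, a smoothing of variance $1+t^{-1/2}$ does produce an exactly log-concave density.
\item The Gaussian factor can be produced by Eldan's stochastic localization \cite{E}. Because of the square root, the third moment bound needed to control this process improves itself.
\item Sets of very small measure can be handled by a separate martingale estimate. This replaces E.~Milman's theorem \cite{M}, which plays that role on $\R^d$.
\end{enumerate}
The control of the covariance process by third moments follows \cite{E,KL}. Localization was applied to small sets in \cite{LV}, and to discrete measures in \cite{ES,CE}.

Section 2 contains the proofs of Theorem \ref{main}, Corollary \ref{conc} and Proposition \ref{quad}. Section 3 treats intrinsic volumes, matroids and lattice points.

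\section{Proofs of Theorem \ref{main} and its consequences}

Log-concavity enters only through the following lemma. Its proof is the discrete Bochner argument of \cite{BCDP}, used in \cite{CW} for \eqref{CW}, run here with exponential instead of linear death rates.

\begin{lem}\label{bochner}
Let $p$ be log-concave with finite support, let $t_1,\dots,t_d>0$ and $\theta\in\R^d$. Let $X$ have mass function proportional to $p(x)\exp\sum_i(\theta_ix_i-t_ix_i^2/2)$. Then, for every $f\colon\Z^d\to\R$,
$$ \Var f(X)\leq\sum_i\Big(1+\frac1{t_i}\Big)\E\big[(\nabla_if(X))^2\big]. $$
\end{lem}

\begin{proof}
A translation only changes $\theta$, so we may assume that $p$ is supported on $\N^d$. Every Lorentzian polynomial is a limit of Lorentzian polynomials with all coefficients positive \cite{BH}. Applying this to \eqref{poly}, we may assume that the support $\Delta$ of $p$ is downward closed in $\N^d$.

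For $x\in\Delta$, put
$$ b_i(x)=\frac{p(x+e_i)}{p(x)},\qquad b_{ij}(x)=\frac{p(x+e_i+e_j)}{p(x)}. $$
Taking a Schur complement in \eqref{def} shows that
\begin{equation}\label{curv}
(b_ib_j-b_{ij})_{1\leq i,j\leq d}\succeq0.
\end{equation}
Let $\gamma_i(0)=0$ and $\gamma_i(k)=e^{t_i(k-1/2)-\theta_i}$ for $k\geq1$. For every function $F$,
\begin{equation}\label{rev}
\E[\gamma_i(X_i)F(X)]=\E[b_i(X)F(X+e_i)].
\end{equation}
Write $D_iu(x)=u(x+e_i)-u(x)$ and $\gamma_i'(x)=\gamma_i(x_i+1)-\gamma_i(x_i)>0$. The operator
$$ \cL u(x)=\sum_j\big[b_j(x)D_ju(x)-\gamma_j(x_j)D_ju(x-e_j)\big] $$
generates an irreducible Markov chain on $\Delta$. By \eqref{rev}, it satisfies $-\E[g\,\cL u]=\sum_i\E[b_i\,D_ig\,D_iu]$. When $b_i(x)>0$, direct computation gives
\begin{align*}
-D_i\cL u(x)={}&\gamma_i'(x)D_iu(x)+\sum_j\big(b_j(x)-b_j(x+e_i)\big)D_ju(x)\\
&-\sum_jb_j(x+e_i)D_iD_ju(x)+\sum_j\gamma_j(x_j)D_iD_ju(x-e_j).
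\end{align*}
Multiply by $b_i(x)D_iu(x)$, sum over $i$ and take expectations. Apply \eqref{rev} to the last sum, and use $b_i(x)b_j(x+e_i)=b_{ij}(x)$. We obtain
$$ \E(\cL u)^2=\sum_i\E\big[b_i\gamma_i'(D_iu)^2\big]+\sum_{i,j}\E\big[(b_ib_j-b_{ij})D_iu\,D_ju\big]+\sum_{i,j}\E\big[b_{ij}(D_iD_ju)^2\big]. $$
By \eqref{curv}, the right-hand side is at least its first sum. Now solve $-\cL u=f-\E f$ on $\Delta$. By Cauchy--Schwarz,
$$ \Var f=\sum_i\E[b_i\,D_if\,D_iu]\leq(\Var f)^{1/2}\Big(\sum_i\E\Big[\frac{b_i}{\gamma_i'}(D_if)^2\Big]\Big)^{1/2}. $$
The lemma follows from \eqref{rev}, since for $k\geq1$,
$$ \frac{\gamma_i(k)}{\gamma_i(k)-\gamma_i(k-1)}\leq\frac1{1-e^{-t_i}}\leq1+\frac1{t_i}.\qedhere $$
\end{proof}

The one deep result that we import is the continuous theorem.

\begin{theo}[\cite{SZ}, \cite{BKL}, \cite{BK}]\label{KLS}
If $Y$ has a log-concave density on $\R^d$, then every locally Lipschitz $\varphi$ satisfies
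$$ \Var\varphi(Y)\leq C\,\|\Cov Y\|\,\E|\grad\varphi(Y)|^2. $$
\end{theo}

We first make two reductions. It suffices to prove the second inequality of Theorem \ref{main}, and to do so for finite supports. Indeed, conditioning on a cube of probability at least $1/2$ at most doubles the covariance. One then lets the cube grow, using $\Var f(X)=\frac12\E(f(X)-f(X'))^2$ for an independent copy $X'$.

Next we rescale. Put $L=\log(3d)>1$ and $h_i=(1+w_i/L)^{-1/2}\leq1$. Let $\mu$ be the law of $(h_1X_1,\dots,h_dX_d)$, so that $\|\Cov\mu\|\leq L$. From now on, $X$ denotes a point of the rescaled lattice with the law under consideration, and $\bar X$ is $X$ minus its mean. For a probability measure $\nu$ on the support of $\mu$, set
$$ \cE_\nu(f)=\sum_i h_i^{-2}\,\E_\nu\big(f(X)-f(X-h_ie_i)\big)^2,\qquad v(\nu)=\|\Cov\nu\|+L. $$
Since $Lh_i^{-2}=w_i+L$ and $v(\mu)\leq2L$, our goal is
\begin{equation}\label{goal}
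\Var_\mu f\leq C\,v(\mu)\,\cE_\mu(f).
\end{equation}

Let $\nu_{t,\theta}$ be the probability measure proportional to $e^{\langle\theta,x\rangle-t|x|^2/2}\nu$. The family $\cF=\{\mu_{t,\theta}:t\geq0,\ \theta\in\R^d\}$ is closed under this operation. Lemma \ref{bochner} shows that for $\nu\in\cF$, $t>0$ and $\theta\in\R^d$,
\begin{equation}\label{H}
\Var_{\nu_{t,\theta}}f\leq\Big(1+\frac1t\Big)\cE_{\nu_{t,\theta}}(f),\qquad\|\Cov\nu_{t,\theta}\|\leq1+\frac1t.
\end{equation}
The second bound is the first applied to linear functions. The next lemma replaces $1/t$ by its square root.

\begin{lem}\label{smooth}
Let $\nu\in\cF$, $t>0$, $\theta\in\R^d$ and $\rho=\nu_{t,\theta}$. Then, for every $f$,
$$ \Var_\rho f\leq C\big(\|\Cov\rho\|+1+t^{-1/2}\big)\,\cE_\rho(f). $$
\end{lem}

\begin{proof}
Let $s=1+t^{-1/2}$ and $Y=X+\sqrt s\,G$, where $X$ has law $\rho$ and $G$ is an independent standard Gaussian vector. Given $Y=y$, the law of $X$ is $\nu_{t+1/s,\,\theta+y/s}$. The choice of $s$ gives
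$$ 1+\frac1{t+1/s}\leq s. $$
Hence, by \eqref{H},
$$ \Cov(X\mid Y)\preceq sI,\qquad\E\Var(f(X)\mid Y)\leq s\,\cE_\rho(f). $$
The density $q$ of $Y$ satisfies $\Hess\log q(y)=s^{-2}\Cov(X\mid Y=y)-s^{-1}I\preceq0$, so it is log-concave.

Let $\varphi(y)=\E[f(X)\mid Y=y]$. Then $\grad\varphi(Y)=s^{-1}\Cov(f(X),X\mid Y)$, and Cauchy--Schwarz gives
$$ |\grad\varphi(Y)|^2\leq s^{-1}\Var(f(X)\mid Y). $$
By Theorem \ref{KLS}, $\Var\varphi(Y)\leq C(\|\Cov\rho\|+s)\,\cE_\rho(f)$. Adding $\E\Var(f(X)\mid Y)$ completes the proof.
\end{proof}

We now recall stochastic localization \cite{E,KL}. Given $\nu\in\cF$, let $X$ have law $\nu$, and let $\theta_t=tX+B_t$ with $B$ an independent Brownian motion. The conditional law of $X$ given $(\theta_r)_{r\leq t}$ is $\nu_t:=\nu_{t,\theta_t}\in\cF$. Let $A_t$ be its covariance matrix, and for any measure $\rho$ let
$$ H_u(\rho)=\E_\rho\big[\langle u,\bar X\rangle\,\bar X\bar X^T\big]. $$
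There is a Brownian motion $W$, in the filtration of $(\theta_t)$, such that
\begin{equation}\label{SDE}
d\,\E_{\nu_t}f=\big\langle\Cov_{\nu_t}(f,X),dW_t\big\rangle,\qquad dA_t=\sum_iH_{e_i}(\nu_t)\,dW_{t,i}-A_t^2\,dt.
\end{equation}
All coefficients are bounded because the support is finite. Note also that $\E\,\cE_{\nu_t}(f)=\cE_\nu(f)$.

Let $\beta\geq1$ be the smallest number such that
\begin{equation}\label{beta}
\Var_\nu\langle\bar X,M\bar X\rangle\leq\beta\,v(\nu)^2\,\|M\|_{\HS}^2
\end{equation}
for all $\nu\in\cF$ and all symmetric $M$. It is finite because the support is bounded. We first derive estimates in terms of $\beta$, and then use them to bound $\beta$.

\begin{lem}\label{cov}
Let $\nu\in\cF$ and $v=v(\nu)$.
\begin{enumerate}
\item[(a)] For every unit vector $u$, $\ \E_\nu\exp\big(\langle u,\bar X\rangle/\sqrt{\beta v}\big)\leq e^2$.
\item[(b)] Let $\tau=\inf\{t:\|A_t\|\geq2v\}$ and $t_k=1/(162\beta vk)$. For every real $k\geq L$, $\ \P(\tau\leq t_k)\leq e^{-2k}$.
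\item[(c)] For every real $k\geq L$ and every $f$,
$$ \Var_\nu f\leq C\big(v+\sqrt{\beta vk}\big)\,\cE_\nu(f)+2e^{-k}\|f\|_{L^4(\nu)}^2. $$
\end{enumerate}
\end{lem}

\begin{proof}
We have $\tr(H_u(\rho)M)=\Cov_\rho(\langle u,X\rangle,\langle\bar X,M\bar X\rangle)$. Thus Cauchy--Schwarz and \eqref{beta} give
\begin{equation}\label{third}
\|H_u(\rho)\|_{\HS}^2\leq\beta\,v(\rho)^3\qquad\text{for }\rho\in\cF,\ |u|=1.
\end{equation}

(a) The derivative of $\Cov\nu_{0,\lambda u}$ in $\lambda$ is $H_u(\nu_{0,\lambda u})$. By \eqref{third}, the function $\lambda\mapsto v(\nu_{0,\lambda u})^{-1/2}$ is Lipschitz with constant $\sqrt\beta/2$. Hence $v(\nu_{0,\lambda u})\leq4v$ for $0\leq\lambda\leq(\beta v)^{-1/2}$. On this interval, the second derivative of $\log\E_\nu e^{\lambda\langle u,\bar X\rangle}$ is therefore at most $4v$. This function vanishes to first order at $0$, so it is at most $2v\lambda^2\leq2$.

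(b) For $t\leq\tau$ we have $v(\nu_t)\leq3v$. The third moment tensor is symmetric, so for a unit vector $u$,
$$ \sum_i|H_{e_i}(\nu_t)u|^2=\|H_u(\nu_t)\|_{\HS}^2\leq27\beta v^3. $$
That is, $\sum_iH_{e_i}(\nu_t)^2\preceq27\beta v^3I$. Let $N_t=\int_0^{t\wedge\tau}\sum_iH_{e_i}(\nu_r)\,dW_{r,i}$. For symmetric matrices, the second derivative of $N\mapsto\tr e^N$ in the direction $H$ is at most $\tr(e^NH^2)$. It\^o's formula then gives, for $\lambda>0$,
$$ \E\tr e^{\lambda N_t}\leq d\exp\big(\tfrac{27}2\lambda^2\beta v^3t\big). $$
By \eqref{SDE}, $A_{t\wedge\tau}\preceq A_0+N_t$. So on $\{\tau\leq t\}$ the largest eigenvalue of $N_t$ is at least $v$. Taking $\lambda=1/(27\beta v^2t)$ yields
$$ \P(\tau\leq t)\leq d\,e^{-1/(54\beta vt)}. $$
At $t=t_k$ the right-hand side is $de^{-3k}\leq e^{-2k}$.

(c) By \eqref{SDE}, the drift of $V_t=\Var_{\nu_t}f$ is $-|\Cov_{\nu_t}(f,X)|^2$, which is at least $-2vV_t$ before time $\tau$. Take $t=t_k$. Since $e^{2vt}\leq2$, we get $\Var_\nu f\leq2\,\E V_{t\wedge\tau}$. By Lemma \ref{smooth},
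$$ \E[V_t;\,\tau>t]\leq C\big(v+t^{-1/2}\big)\,\cE_\nu(f). $$
By (b) and Cauchy--Schwarz,
$$ \E[V_\tau;\,\tau\leq t]\leq\E[f(X)^2;\,\tau\leq t]\leq e^{-k}\|f\|_{L^4(\nu)}^2.\qedhere $$
\end{proof}

\begin{lem}\label{boot}
We have $\beta\leq C$.
\end{lem}

\begin{proof}
Let $\nu\in\cF$, $v=v(\nu)$, and $q=\langle\bar X,M\bar X\rangle$ with $\|M\|_{\HS}=1$. The $i$-th difference quotient of $q$ is $2(M\bar X)_i-h_iM_{ii}$. Therefore
\begin{equation}\label{energy}
\cE_\nu(q)=4\tr(M^2\Cov\nu)+\sum_ih_i^2M_{ii}^2\leq4\|\Cov\nu\|+1\leq4v.
\end{equation}
Since $|q|\leq\sum_i\bar X_i^2$, Lemma \ref{cov}(a) gives $\|q\|_{L^4(\nu)}\leq Cd\beta v$.

Apply Lemma \ref{cov}(c) with $k=2L+2\log\beta$. Then $e^{-k}d^2\beta^2\leq1$, and $k\leq2v\log(e\beta)$ because $1\leq L\leq v$. We obtain
$$ \Var_\nu q\leq C\sqrt{\beta\log(e\beta)}\;v^2. $$
This holds for all $\nu\in\cF$ and all such $M$. Hence $\beta\leq C\sqrt{\beta\log(e\beta)}$, and since $\beta$ is finite, it is bounded by an absolute constant.
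\end{proof}

Lemma \ref{cov}(c) is not enough for functions supported on very small sets. For these, we show that a small set is likely to remain a minority up to a time of order $1/v$, however small it is.

\begin{lem}\label{small}
Let $\nu\in\cF$, $v=v(\nu)$ and $T=1/(43200\beta v)$. If $0<\nu(S)\leq e^{-L-300}$, then
$$ \E\big[\nu_T(S);\ \nu_T(S)>\tfrac12\big]\leq\frac{\nu(S)}{16}. $$
\end{lem}

\begin{proof}
Put $a_t=\nu_t(S)\in(0,1]$, $\ell_t=\log(1/a_t)$ and $\delta_t=\E_{\nu_t}[X\mid S]-\E_{\nu_t}X$. By \eqref{SDE}, $da_t=a_t\langle\delta_t,dW_t\rangle$. Jensen's inequality gives, for a unit vector $u$ and $\lambda>0$,
$$ \lambda\langle u,\delta_t\rangle\leq\ell_t+\log\E_{\nu_t}e^{\lambda\langle u,\bar X\rangle}. $$
We bound the last term in two ways. By \eqref{H}, applied to the linear tilts of $\nu_t$, it is at most $(1+1/t)\lambda^2/2$. By Lemma \ref{cov}(a), it is at most $2$ when $\lambda=(\beta v(\nu_t))^{-1/2}$. Consequently,
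\begin{equation}\label{shift}
|\delta_t|^2\leq2\Big(1+\frac1t\Big)\ell_t\quad\text{for }t>0,\qquad|\delta_t|^2\leq3\beta v(2+\ell_t)^2\quad\text{for }t\leq\tau.
\end{equation}

Consider the function
$$ \Phi(a)=\frac a{2+\log(1/a)},\qquad0<a\leq1. $$
With $g=1/(2+\log(1/a))$, we have $\Phi'=g+g^2$ and $\Phi''=(g^2+2g^3)/a$. So the drift of $\Phi(a_t)$ is
$$ R_t=\frac{a_t}2\cdot\frac{4+\ell_t}{(2+\ell_t)^3}\,|\delta_t|^2. $$
Since $\ell(4+\ell)\leq(2+\ell)^2$ and $4+\ell\leq2(2+\ell)$, the bounds \eqref{shift} become
\begin{equation}\label{drift}
R_t\leq\Big(1+\frac1t\Big)\Phi(a_t)\quad\text{for }t>0,\qquad R_t\leq3\beta v\,a_t\quad\text{for }t\leq\tau.
\end{equation}

Take $k=\ell_0\geq L+300$, so that $a_0=e^{-k}$ and $t_k\leq T\leq1$. Up to time $t_k$ we use the second bound in \eqref{drift}, the martingale property of $a_t$, the inequality $\Phi\leq1/2$, and Lemma \ref{cov}(b):
$$ \E\Phi(a_{t_k})\leq\E\Phi(a_{t_k\wedge\tau})+\tfrac12\P(\tau\leq t_k)\leq\frac{a_0}k+3\beta v\,t_k\,a_0+\frac{e^{-2k}}2\leq\frac{2a_0}k. $$
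From $t_k$ to $T$ we use the first bound in \eqref{drift} and Gr\"onwall's lemma:
$$ \E\Phi(a_T)\leq e^T\,\frac T{t_k}\cdot\frac{2a_0}k\leq900\,\beta vT\,a_0=\frac{a_0}{48}. $$
Finally, $a\leq3\Phi(a)$ when $a>1/2$.
\end{proof}

We can now finish the proof.

\begin{proof}[Proof of Theorem \ref{main}]
Write $v=v(\mu)$. We first show that if $0\leq f\leq1$ and $S=\{f>0\}$ has $\mu(S)\leq1/2$, then
\begin{equation}\label{level}
\E_\mu f^2\leq Cv\,\cE_\mu(f)+\frac{\mu(S)}{16}.
\end{equation}
We may assume that $\mu(S)>0$. For any measure $\rho$ with $\rho(S)\leq1/2$, Cauchy--Schwarz gives $\E_\rho f^2\leq2\Var_\rho f$.

Suppose that $\mu(S)>e^{-L-300}$. Apply Lemma \ref{cov}(c) with $k=L+305$. Since $k\leq Cv$, $\beta\leq C$ and $4e^{-k}\leq\mu(S)/16$, we obtain \eqref{level}.

Otherwise, localize $\mu$ up to the time $T$ of Lemma \ref{small}. Almost surely,
$$ \E_{\mu_T}f^2\leq2\Var_{\mu_T}f+\mu_T(S)\,\mathbf 1_{\{\mu_T(S)>1/2\}}. $$
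Take expectations. Then \eqref{H} and Lemma \ref{small} give \eqref{level}, because $1+1/T\leq Cv$.

It remains to apply the usual truncation argument (see \cite{BCLS}). Let $f\geq0$ satisfy $\mu(f>0)\leq1/2$. For $j\in\Z$, let $f_j=\min\{(2^{-j}f-1)_+,1\}$, and put
$$ Q=\sum_{j\in\Z}4^j\mu(f>2^j)<\infty. $$
The functions $2^jf_j$ are nondecreasing functions of $f$ and sum to $f$. Hence $\sum_j4^j\cE_\mu(f_j)\leq\cE_\mu(f)$. Applying \eqref{level} to each $f_j$ gives
$$ \frac Q4=\sum_j4^j\mu(f>2^{j+1})\leq\sum_j4^j\,\E_\mu f_j^2\leq Cv\,\cE_\mu(f)+\frac Q{16}. $$
Thus $\E_\mu f^2\leq4Q\leq Cv\,\cE_\mu(f)$. For a general $f$ with median $m$, apply this to $(f-m)_+$ and $(m-f)_+$. This proves \eqref{goal}.
\end{proof}

The corollary and the proposition follow by standard arguments.

\begin{proof}[Proof of Corollary \ref{conc}]
Let $K\geq1$ denote the constant $C(\sigma^2+\log(3d))$ of Theorem \ref{main}. The theorem shows that $f(X)$ is square integrable, so by truncation we may assume that $f$ is bounded. Let $m(\lambda)=\E e^{\lambda(f(X)-\E f(X))}$. For $|\lambda|\leq1$, we have $|\nabla e^{\lambda f/2}|\leq|\lambda|e^{\lambda f/2}$ on the support of $X$. Theorem \ref{main} therefore gives
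$$ (1-K\lambda^2)\,m(\lambda)\leq m(\lambda/2)^2. $$
Iterating yields $m(\lambda)\leq e^{4K\lambda^2}\leq e$ for $|\lambda|\leq1/(2\sqrt K)$. By Markov's inequality, the probability in question is at most $\min\{1,2e^{1-t/(2\sqrt K)}\}\leq2e^{-t/(6\sqrt K)}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{quad}]
For the quadratic form $q$ in the statement, the computation \eqref{energy} gives $\E|\nabla q|^2\leq(4\sigma^2+1)\|M\|_{\HS}^2$. Now apply Theorem \ref{main}.
\end{proof}

\section{Concentration for intrinsic volumes, matroids and lattice points}

We begin with intrinsic volumes. For a convex body $K\subset\R^n$, the Wills functional is $W(K)=\sum_jV_j(K)$. The intrinsic volume random variable $Z_K$ of \cite{LMNPT} takes the value $j$ with probability $V_j(K)/W(K)$.

Suppose that $K=K_1+\dots+K_d$ is a Minkowski sum. For $y\in[0,\infty)^d$, we can expand
$$ W(y_1K_1+\dots+y_dK_d)=\sum_{x\in\N^d}c_x\,y^x,\qquad c_x\geq0. $$
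Define a random vector $Z$ by $\P(Z=x)=c_x/W(K)$. It records how the degree is shared among the summands, and $Z_1+\dots+Z_d$ has the law of $Z_K$.

\begin{coro}\label{intrinsic}
The vector $Z$ is ultra log-concave. Consequently, if $|\nabla f|\leq1$ on its support, then for all $t\geq0$,
$$ \P\big(|f(Z)-\E f(Z)|\geq t\big)\leq2\exp\Big(-\frac{ct}{\sqrt{\|\Cov Z\|+\log(3d)}}\Big). $$
\end{coro}

\begin{proof}
Embed the bodies in $\R^N$ with $N\geq n$, and let $\kappa_m$ be the volume of the unit ball $B_2^m$. By the Steiner formula,
$$ \mathrm{vol}_N\big(y_0B_2^N+y_1K_1+\dots+y_dK_d\big)=\sum_x\kappa_{N-\Sigma x}\,c_x\,y_0^{N-\Sigma x}y^x. $$
This polynomial is Lorentzian \cite[Theorem 4.1]{BH}. Hence $x\mapsto x!\,c_x\,r_{\Sigma x}$ is log-concave, where $r_j=(N-j)!\,\kappa_{N-j}$. Log-concavity is preserved under multiplication by $r_0^{-1}(2\pi N)^{\Sigma x/2}$. Since $\kappa_{m-1}/\kappa_m\sim\sqrt{m/(2\pi)}$, we have $(2\pi N)^{j/2}r_j/r_0\to1$ as $N\to\infty$, for each fixed $j$. The support does not depend on $N$, and \eqref{def} passes to the limit. So $x!\,c_x$ is log-concave, and Corollary \ref{conc} applies.
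\end{proof}

The same bound holds for matroids. Let $B$ be a uniformly random basis of a matroid whose ground set is partitioned into $E_1,\dots,E_d$. The vector $(|B\cap E_i|)_{i\leq d}$ has a Lorentzian generating polynomial \cite[Theorems 2.10 and 3.10]{BH}, so it is ultra log-concave. Its Lipschitz functions therefore concentrate at the scale given by its covariance, however large the rank is.

Finally, Theorem \ref{main} determines the relaxation time of a natural random walk. Let $p$ be a log-concave mass function supported on at least two points of a hyperplane $\{\Sigma x=N\}$. One example is the uniform distribution on the lattice points of an integral generalized permutohedron \cite[Theorem 3.10]{BH}. From the state $x$, the \emph{exchange walk} chooses $i\in\{1,\dots,d\}$ uniformly. It then moves to $x-e_i+e_j$, where $j\in\{1,\dots,d\}$ is chosen with probability proportional to $p(x-e_i+e_j)$.

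\begin{coro}\label{walk}
Let $\sigma^2$ be the largest eigenvalue of the covariance matrix of $p$. The inverse spectral gap $t_{\mathrm{rel}}$ of the exchange walk satisfies
$$ d\,\sigma^2\leq t_{\mathrm{rel}}\leq C\,d\big(\sigma^2+\log(3d)\big). $$
\end{coro}

\begin{proof}
The walk is reversible with respect to $p$. Its Dirichlet form, for $f$ defined on $\{\Sigma x=N\}$, is
$$ \frac1d\sum_{\Sigma z=N-1}\ \min_{m\in\R}\ \sum_{j=1}^dp(z+e_j)\big(f(z+e_j)-m\big)^2. $$
This is the minimum of $\frac1d\E|\nabla f(X)|^2$ over all extensions of $f$ to $\{\Sigma z=N-1\}$. The upper bound follows by applying Theorem \ref{main} to a minimizing extension. The lower bound follows by testing linear functions.
\end{proof}

\end{document}
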